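# The number of perfect binary codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B(n)$ be the number of perfect single-error-correcting binary codes of length $n=2^r-1$. Vasil'ev showed in 1962 that $\log_2B(n)\ge 2^{(n+1)/2}/(n+1)$. The known upper bounds on $\log_2 B(n)$ have the form $2^{n-o(n)}$. We prove that Vasil'ev's bound on the logarithm is asymptotically exact:
$$\log_2B(n)=(1+o(1))\,\frac{2^{(n+1)/2}}{n+1}.$$
We also determine, up to a constant factor, the logarithm of the number of $n$-ary quasigroups of any fixed even order.

## 1. Introduction

A set $C\subseteq\mathbb F_2^n$ is a *1-perfect code* if the Hamming balls of radius 1 centred at its elements partition $\mathbb F_2^n$. Such codes exist exactly when $n+1$ is a power of two. Let $B(n)$ be their number, and put
$$m=n+1,\qquad h=m/2,\qquad T=2^h/m .$$

### Previous results

Let $H$ be the Hamming code of length $h-1$, so that $|H|=T$. Vasil'ev [12] showed that each function $\varphi:H\to\mathbb F_2$ gives a different 1-perfect code
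$$\Big\{\big(u,\;u+v,\;\varphi(v)+\textstyle\sum_i u_i\big):u\in\mathbb F_2^{h-1},\ v\in H\Big\}.$$
Hence $\log_2B(n)\ge T$. After improvements by Avgustinovich and Solov'eva, Malyugin, and Krotov, the best lower bound is that of Krotov and Avgustinovich [4]. Its logarithm is $T+\Theta(2^{m/4})$. They conjectured that their bound on $B(n)$ is asymptotically tight.

In the other direction, Avgustinovich [1] proved
$$\log_2B(n)\le 2^{\,n-\frac32\log_2n+\log_2\log_2(en)},$$
in the form quoted in [4]. Potapov's book of September 2026 lists the asymptotic number of these codes among the well-known open problems of the area. It asks for any upper bound on $B(n)$ better than $2^{2^{n-o(n)}}$ [9, §1.4].

### New results

**Theorem 1.** As $n=2^r-1\to\infty$,
$$\log_2B(n)=\big(1+O(n^{-1/10})\big)\,\frac{2^{(n+1)/2}}{n+1}.$$

The same formula holds for the number of inequivalent codes, since an equivalence class has at most $2^nn!$ members. Theorem 1 solves the problem posed in [9, §1.4] and proves the logarithmic form of the Krotov–Avgustinovich conjecture. We do not prove their full conjecture, which concerns $B(n)$ itself up to a factor $1+o(1)$.

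The simplest part of the argument also applies to the number $Q(n,k)$ of $n$-ary quasigroups (Latin hypercubes) of order $k$. For $k\ge5$, Potapov and Krotov [10] proved $\log_2Q(n,k)\le c_k(k-2)^n$. The second question of their Problem 2 asks whether the exponential growth rate of $\log Q(n,k)$ is at most $k/2$. The answer is yes.

**Theorem 2.** For all $n,k\ge1$ we have $\ln Q(n,k)\le (k-1)(k/2)^n$.

For even $k$ it is known that $Q(n,k)\ge2^{(k/2)^n}$ [6]. Hence $\log Q(n,k)=\Theta_k((k/2)^n)$ for even $k$.

### Method

We count by reconstruction, as Krotov and Potapov [5] did for $n$-quasigroups of order 4. They reconstruct the object in stages and bound the number of extensions at each stage. They then sharpen the count by showing that a non-unique extension forces a nearly linear structure: two extensions force a semilinear quasigroup, and more than two force a linear one.

We reconstruct a perfect code point by point, in a random lexicographic order. After a small set of exceptions has been recorded, each ambiguous step forces a locally linear structure, which we call a frame. It also forces this frame to be essentially unique. These two facts leave only $(1+o(1))T$ ambiguous steps, each costing one bit.

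Revealing an object in random order is the idea behind the arguments of Radhakrishnan [11], Paturi, Pudlák and Zane [8], and Linial and Luria [7]. It matters here that the order is lexicographic rather than uniformly random. Recording a small exceptional set first is in the spirit of Kleitman and Winston [3].

Besides the Markov and Chernoff inequalities, the upper bound in Theorem 1 uses one external result.

**Finner's inequality [2].** Let $Y_1,\dots,Y_r$ be nonnegative functions of finitely many independent random variables. If each variable is an argument of at most $d$ of the functions, then $\mathbb E\prod_jY_j\le\prod_j(\mathbb E\,Y_j^d)^{1/d}$.

## 2. Matchings and random orders

Identify vectors of $\mathbb F_2^m$ with subsets of $\{1,\dots,m\}$, so that $+$ is symmetric difference. Let $X$ be the set of vectors of even weight, which we call *points*.

From now on, a *code* is a set $C\subseteq X$ such that every vector of odd weight is at distance 1 from exactly one element of $C$. Appending a parity bit is a bijection from the 1-perfect codes of length $n$ to these codes. Every code has $2^{m-1}/m$ elements.

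A *pair* is a set of two coordinates. A *matching* is a set of disjoint pairs, and it is *perfect* if it has $h$ pairs. For a matching $I$, we write $z+I$ for $z+\bigcup I$. Two points are *adjacent* if their sum is a pair. No two words of a code are adjacent.

For a set $A\subseteq X$ without adjacent points and for $z\in X$, put
$$M_A(z)=\{\text{pairs }W: z+W\in A\}.$$

**Lemma 3.**

1. $M_A(z)$ is a matching.
2. If $z$ and $z'$ are adjacent, then $M_A(z)\cap M_A(z')=\varnothing$.
3. If $C$ is a code and $z\in X\setminus C$, then $M_C(z)$ is perfect.

*Proof.* If $W$ and $W'$ share exactly one coordinate, then $z+W$ and $z+W'$ are adjacent. This gives (1). If $z$ and $z'$ are adjacent, so are $z+W$ and $z'+W$. This gives (2). For (3), the codeword at distance 1 from $z+\{i\}$ is not $z$, so it is $z+W$ for a pair $W\ni i$. ∎

Give each coordinate $i$ a uniform *time* $\tau_i\in[0,1]$ and a uniform bit $a_i$, all independent. Write $\omega=(\tau,a)$. We may assume that the times are distinct. For a set $S$ of coordinates, let $\tau(S)=\min_{i\in S}\tau_i$, with $\tau(\varnothing)=\infty$. The coordinate attaining the minimum is the *leader* of $S$. We call $S$ *earlier* than $S'$ if $\tau(S)<\tau(S')$.

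Order $X$ lexicographically: for $x\ne y$,
$$x\prec y\iff x_i=a_i,\text{ where $i$ is the leader of }x+y .$$
Minima of sets of points refer to this order.

### A first bound

The following argument is not needed later, but it shows the mechanism. Let $E(C)$ be the set of points $x\notin C$ such that $x\prec x+W$ for all $W\in M_C(x)$. The $h$ pairs of $M_C(x)$ are disjoint, so this event has probability $2^{-h}$. Hence $\mathbb E|E(C)|\le2^{h-1}$.

For fixed $\omega$, the set $E(C)$ determines $C$. Indeed, suppose that $x=\min(C\triangle C')$ lies in $C'$. The words of $C$ adjacent to $x$ are not in $C'$, so they all come after $x$. Thus $x\in E(C)\setminus E(C')$.

By Markov's inequality and averaging, for some $\omega$ at least half of all codes satisfy $|E(C)|\le2^h$. Therefore
$$\log_2B(n)\le m2^h+1=m^2T+1.$$
Sections 3–6 remove the factor $m^2$.

### Parameters

From now on $m$ is sufficiently large. Put
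$$\eta=m^{-1/10},\qquad t=50\log_2m,\qquad \rho=2t+6,\qquad \lambda=\sqrt{10\ln m/h}.$$
Note that $\eta t^3\to0$.

A set $S$ of coordinates is *late* if $\tau(S)\ge\eta$, and *terminal* if $\tau(S)>1-\lambda$. Terminal sets are late. We say that $S$ *descends at* $x$ if $S$ is not terminal and $x+S\prec x$. A matching descends at $x$ if its union does. The definition of the order gives
$$S\text{ descends at }x\ \text{ and }\ \tau(S)<\tau(z+x)\quad\Longrightarrow\quad z+S\prec x. \tag{1}$$

Call $\omega$ *regular* if, for both $\alpha=\eta$ and $\alpha=\eta^4$, at most $4\alpha h$ coordinates have time less than $\alpha$. By Chernoff's bound, $\omega$ is regular with probability at least $1-2\exp(-\eta^4m/3)$. For regular $\omega$, all but at most $4\eta h$ pairs of any matching are late.

## 3. Frames and forks

Let $C$ be a code and $c\in C$. A matching $R$ is *linear at $c$* if $c+I\in C$ for every $I\subseteq R$ of even size. A nonempty matching $N$ is a *frame at $c$* if it has the following two properties.

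* **(F1)** $|M_C(c+W)\cap N|\ge(1-8\eta)h$ for every $W\in N$.
* **(F2)** All but at most a fraction $10\eta t$ of the $t$-element subsets of $N$ are linear at $c$.

In particular, a frame has at least $(1-8\eta)h$ pairs.

Suppose that $c$ has a frame. If the union of all frames at $c$ is a matching, call $c$ *simple* and denote this union by $N(c)$. Otherwise call $c$ *double*, and fix two frames $N_1(c),N_2(c)$ whose union is not a matching. These notions and choices depend on $C$ but not on $\omega$.

**Lemma 4.** If $c$ is double and $M$ is any perfect matching, then one of $N_1(c),N_2(c)$ has at least $\eta h$ pairs outside $M$.

*Proof.* Write $N_i=N_i(c)$. Choose $W_1\in N_1$ and $W_2\in N_2$ sharing exactly one coordinate. The points $c+W_1$ and $c+W_2$ are adjacent, so $M_C(c+W_1)$ and $M_C(c+W_2)$ are disjoint. By (F1), $|N_i\setminus M_C(c+W_i)|\le8\eta h$. Hence $|N_1\cap N_2|\le16\eta h$.

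If both frames had fewer than $\eta h$ pairs outside $M$, each would contain at least $(1-9\eta)h$ pairs of $M$. They would then share at least $(1-18\eta)h$ pairs, a contradiction. ∎

Now let $\omega$ be given. Let $c\in C$ be simple, let $U\in N(c)$, and put $z=c+U$. We call $(c,U)$ a *fork* of $C$ if both of the following hold.

* **(K1)** Every pair of $M_C(z)\cap N(c)$ other than $U$ is earlier than $U$.
* **(K2)** $z\prec z+W$ for every $W\in M_C(z)$ that is earlier than $U$.

The *location* of this fork is $\min\{c,z\}$. Let $f(C)$ be the number of forks of $C$.

**Lemma 5.** For every code $C$, we have $\mathbb E f(C)\le T/(1-16\eta)$.

*Proof.* Fix $c,U,z$ as above and let $g=|M_C(z)\cap N(c)|$. This intersection contains $U$, and $g\ge(1-8\eta)h$ by (F1).

The times of the $h$ pairs of $M_C(z)$ are independent and identically distributed. Let $\xi$ be the conditional probability, given $\tau(U)$, that another specified pair of this matching is later than $U$. Then $\xi$ is uniform on $[0,1]$.

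Given $\xi$, the requirements on the other pairs are independent. Each of the other $g-1$ pairs in $N(c)$ meets its requirement with probability $(1-\xi)/2$. Each of the remaining $h-g$ pairs does so with probability $\xi+(1-\xi)/2=(1+\xi)/2$. Thus $(c,U)$ is a fork with probability
$$2^{1-h}\int_0^1(1-\xi)^{g-1}(1+\xi)^{h-g}\,d\xi\le2^{1-h}\int_0^1(1-\xi)^{2g-h-1}\,d\xi\le\frac{2^{1-h}}{(1-16\eta)h}.$$
There are at most $h|C|$ choices of $(c,U)$, and $2^{1-h}|C|=T$. ∎

## 4. The exceptional set

Fix a code $C$ and a point $x\notin C$, and write $M=M_C(x)$. Call $x$ *exposed* for $C$ if no pair of $M$ descends at $x$. A pair is terminal with probability $\lambda^2$, so
$$\Pr(x\text{ is exposed})=\Big(\frac{1+\lambda^2}{2}\Big)^h\le2^{-h}m^{10}. \tag{2}$$
Let $\Pr_x$ denote probability conditioned on this event. Under $\Pr_x$, the data (times and bits) belonging to different pairs of $M$ are still independent.

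Define
$$Z(x)=\{z\in X:|M_C(z)\cap M|>h/2\}.$$
By Lemma 3(2), $Z(x)$ has no adjacent points. Let $\mathcal L(x)$ be the following list of matchings. For each point $z$ with $|z+x|\le\rho$, include $M_C(z)$ and $M_{Z(x)}(z)$. If $z$ is a double codeword, also include $N_1(z)$ and $N_2(z)$. This list does not depend on $\omega$, and it has at most $4(m+1)^\rho=\exp(O(\log^2m))$ members.

An exposed point $x$ is *typical* for $C$ if it has the following three properties.

* **(T1)** $M$ contains a terminal pair.
* **(T2)** Let $N\in\mathcal L(x)$ satisfy $|N\setminus M|\ge\eta h$, and let $\alpha\in\{\eta,\eta^4\}$. Then at least $\alpha^2\eta h/32$ pairs of $N$ have time less than $\alpha$ and descend at $x$.
* **(T3)** Let $V$ be a pair with $x+V\notin C$. Then at least a fraction $1/(4096t^2)$ of the $t$-element subsets of $M_C(x+V)$ contain a subset $I$ of even size that descends at $x$ and satisfies $x+I\notin C$.

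Let $\operatorname{Exc}(C)$ be the set of exposed points that are not typical. It is disjoint from $C$.

**Proposition 6.** For every code $C$, we have $\mathbb E|\operatorname{Exc}(C)|\le2^hm^{-10}$.

The proof needs a sampling lemma and a counting lemma.

**Lemma 7.** Let $S_1,\dots,S_r$ be fixed sets of at most $q$ coordinates, repetitions allowed. Suppose that none is a union of pairs of $M$, and that every coordinate lies in at most $k$ of them. Let $0<\alpha\le1/(4q)$. Then, with $\Pr_x$-probability at least $1-\exp(-\alpha^2r/(256k))$, at least $\alpha^2r/32$ of the sets have time less than $\alpha$ and descend at $x$.

*Proof.* For each $j$, choose $\{u,u'\}\in M$ with $u\in S_j$ and $u'\notin S_j$. Let $\mathcal E_j$ be the event that

* $\tau_{u'}<\tau_u<\alpha$, $\;x_{u'}=a_{u'}$ and $x_u\ne a_u$; and
* every other pair of $M$ that meets $S_j$ has time at least $\alpha$.

On $\mathcal E_j$, the set $S_j$ has leader $u$, has time less than $\alpha$, and descends at $x$.

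The first condition has unconditional probability $\alpha^2/8$, and it implies that $\{u,u'\}$ does not descend. So its $\Pr_x$-probability is at least $\alpha^2/8$. For any $W\in M$,
$$\Pr\nolimits_x(\tau(W)\ge\alpha)=\frac{(1-\alpha)^2+\lambda^2}{1+\lambda^2}\ge(1-\alpha)^2 .$$
Hence $\Pr_x(\mathcal E_j)\ge(\alpha^2/8)(1-\alpha)^{2q}\ge\alpha^2/16$.

Each pair of $M$ is involved in at most $d=2k$ of the events. Let $\Sigma$ be the number of events that occur, and put $\mu=\alpha^2r/16$. Finner's inequality with $Y_j=\exp(-\mathbf 1_{\mathcal E_j}/d)$ gives
$$\mathbb E_x\,e^{-\Sigma/d}\le e^{-(1-1/e)\mu/d}.$$
By Markov's inequality, $\Pr_x(\Sigma<\mu/2)\le e^{-(1/2-1/e)\mu/d}\le e^{-\mu/(8d)}$. ∎

Call a matching $R$ *clean* for $x$ if, whenever $I\subseteq R$ has even size and $x+I\notin C$, the set $\bigcup I$ is a union of pairs of $M_C(x)$. Call $x\notin C$ a *hole* if, for some pair $V$ with $x+V\notin C$, at least half of the $t$-element subsets of $M_C(x+V)$ are clean for $x$. This notion does not depend on $\omega$.

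**Lemma 8.** Every code has at most $2^{m+2}m^{-25}$ holes.

*Proof.* For each hole $x$, fix a pair $V$ as in the definition and put $N=M_C(x+V)$. The perfect matchings $N$ and $M_C(x)$ are disjoint by Lemma 3(2). Their union therefore consists of alternating cycles, each containing at least two pairs of $N$.

Let $R\subseteq N$ be a clean $t$-element set. If $I\subseteq R$ and $\bigcup I$ is a union of pairs of $M_C(x)$, then $I$ consists of all the $N$-pairs of some collection of these cycles. At most $t/2$ cycles have all their $N$-pairs in $R$. Consequently the set
$$Y=\{x+I: I\subseteq R,\ |I|\text{ even}\}$$
contains at most $2^{t/2}$ non-codewords. So among the $2^{t-1}$ points $z=x+J$, with $J\subseteq R$ of odd size, at least $2^{t-1}-t2^{t/2}\ge2^{t-2}$ satisfy $R\subseteq M_C(z)$.

Count the triples $(x,R,z)$ obtained in this way. Each hole gives at least $\frac12\binom ht2^{t-2}$ of them. On the other hand, since $R\subseteq M_C(z)$, there are at most $2^{m-1}\binom ht$ possibilities for $(z,R)$. Each determines
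$$Y=\{z+J:J\subseteq R,\ |J|\text{ odd}\},$$
and $x$ is one of the at most $2^{t/2}$ non-codewords in $Y$. The number of holes is therefore at most $2^{m+2-t/2}=2^{m+2}m^{-25}$. ∎

*Proof of Proposition 6.* Fix $x\notin C$. The probability that $x$ is exposed and violates (T1) is $((1-\lambda^2)/2)^h\le2^{-h}m^{-10}$.

For (T2), apply Lemma 7 to the pairs of $N\setminus M$, with $q=2$ and $k=1$. A union bound shows that (T2) fails with $\Pr_x$-probability at most
$$2|\mathcal L(x)|\exp(-\eta^9h/256)\le\exp(-m^{1/20}).$$

For (T3), suppose that $x$ is not a hole, and fix $V$. From each $t$-element set $R\subseteq M_C(x+V)$ that is not clean, choose a subset $I_R$ witnessing this. Apply Lemma 7 to the sets $\bigcup I_R$, with
$$r\ge\tfrac12\tbinom ht,\qquad q=2t,\qquad k=\tbinom{h-1}{t-1},\qquad\alpha=\tfrac1{8t}.$$
Here $\alpha^2r/32\ge\binom ht/(4096t^2)$ and $r/k\ge h/(2t)$. Summing over $V$, we find that (T3) fails with $\Pr_x$-probability at most
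$$m^2\exp\big(-h/(2^{15}t^3)\big)\le\exp(-m^{1/20}).$$

Combining these estimates with (2) and Lemma 8 gives
$$\mathbb E|\operatorname{Exc}(C)|\le2^{h}\Big(\tfrac12m^{-10}+m^{10}\exp(-m^{1/20})+4m^{-15}\Big)\le2^hm^{-10}.\qquad∎$$

## 5. Two extensions force a fork

This section is deterministic.

**Proposition 9.** Let $\omega$ be regular, and let $C\ne C'$ be codes with $\operatorname{Exc}(C)=\operatorname{Exc}(C')$. Then $\min(C\triangle C')$ is the location of a fork of $C$ and of a fork of $C'$.

*Proof.* Put $D=C\triangle C'$ and $x=\min D$. By symmetry, assume that $x\in C'\setminus C$. Put $M=M_C(x)$, and let $Z=Z(x)$ be defined with respect to $C$.

The common exceptional set is disjoint from both codes. Hence **a point of $D$ that is exposed for one of the codes is typical for that code.**

Adjacent points of $D$ lie in different codes. For $z\in D$, let $P(z)=M_A(z)$, where $A$ is the one of $C,C'$ that does not contain $z$. This is a perfect matching, and
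$$P(z)=\{\text{pairs }W:z+W\in D\}.$$

Since $x=\min D$, we have $x\prec x+W$ for all $W\in M=P(x)$. So $x$ is exposed, and hence typical, for $C$. Let $U$ be the pair of $M$ with the largest time. By (T1), $U$ is terminal. Put
$$y=x+U\in C\setminus C'.$$
Because $U$ is terminal, a set descends at $x$ if and only if it descends at $y$.

Suppose that $W\in P(y)$ is earlier than $U$, and let $i$ be its leader. Then $y+W\in D$, so $x\prec y+W$. The leader of $U+W$ is $i$, and therefore $y_i=x_i=a_i$. This proves
$$y\prec y+W\quad\text{for every }W\in P(y)\text{ earlier than }U. \tag{3}$$
In particular, $y$ is exposed, and hence typical, for $C'$.

Steps 1 and 2 show that near $x$, membership in $D$ is almost invariant under adding a pair of $M$.

**Step 1.** *If $z\in D$, the set $z+x$ is late, and $|z+x|\le\rho-2$, then $|P(z)\setminus M|\le2\eta h$.*

We first prove
$$z\in C'\setminus C,\quad\tau(z+x)\ge\eta^4,\quad|z+x|\le\rho\quad\Longrightarrow\quad|P(z)\setminus M|<\eta h. \tag{4}$$
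Here $P(z)=M_C(z)\in\mathcal L(x)$. If the conclusion failed, (T2) would give a pair $W\in P(z)$ that descends at $x$ and has $\tau(W)<\eta^4$. By (1), $z+W\prec x$. This is impossible because $z+W\in D$. So (4) holds, and every point satisfying its hypotheses lies in $Z$.

It remains to treat $z\in C\setminus C'$. Put $\Gamma=M_Z(z)\in\mathcal L(x)$. By regularity, all but at most $4\eta^4h$ pairs $W\in P(z)$ have $\tau(W)\ge\eta^4$. For these pairs, (4) gives $z+W\in Z$, that is, $W\in\Gamma$. Since $|\Gamma|\le h=|P(z)|$,
$$|\Gamma\setminus P(z)|\le|P(z)\setminus\Gamma|\le4\eta^4h.$$

Suppose that $|\Gamma\setminus M|\ge\eta h$. By (T2), at least $\eta^3h/32>4\eta^4h$ pairs of $\Gamma$ descend at $x$ and have time less than $\eta$. One of them, say $W$, lies in $P(z)$. Then $z+W\in D$, while $z+W\prec x$ by (1). This is a contradiction. Hence $|P(z)\setminus M|\le\eta h+4\eta^4h\le2\eta h$.

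**Step 2.** *If $z\in X\setminus D$, the set $z+x$ is late, and $|z+x|\le\rho-4$, then $z+W\in D$ for at most $8\eta h$ pairs $W\in M$.*

Let $A,A'$ be the two codes in either order, and put
$$\mathcal W=\{W\in M:z+W\in A\setminus A'\}.$$
It suffices to show that $|\mathcal W|\le4\eta h$. Suppose not. Then $z\notin A$. As $z\notin D$, also $z\notin A'$, so $M_{A'}(z)$ is perfect.

The pairs of $M_{A'}(z)$ that are not late cover at most $8\eta h$ coordinates, and the pairs of $\mathcal W$ cover more than that. So some late pair $W'\in M_{A'}(z)$ meets some $W\in\mathcal W$. We have $W'\ne W$, since $z+W\notin A'$. Thus $z'=z+W'\in A'$ is adjacent to $z+W\in A$, and so $z'\in A'\setminus A$.

By Step 1, $P(z')=M_A(z')$ contains all but at most $2\eta h$ pairs of $M$. By Lemma 3(2), it is disjoint from $M_A(z)\supseteq\mathcal W$. Hence $|\mathcal W|\le2\eta h$, a contradiction.

**Step 3.** *Let $N_0$ be the set of late pairs in $P(x)\cap P(y)$. Then $U\in N_0$, and $N_0$ is a frame both at $x$ in $C'$ and at $y$ in $C$.*

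Clearly $U\in N_0\subseteq M$. Step 1 and regularity give $|N_0|\ge(1-6\eta)h$. Let $c\in\{x,y\}$, and let $A$ be the code containing $c$.

For $W\in N_0$ we have $c+W\in D\setminus A$. By Step 1, $M_A(c+W)=P(c+W)$ misses at most $2\eta h$ pairs of $M$. This proves (F1).

For $I\subseteq N_0$, put $\chi(I)=1$ if $c+I\in D$, and $\chi(I)=0$ otherwise. Call $W\in N_0\setminus I$ *sensitive for $I$* if $\chi(I\cup\{W\})\ne\chi(I)$. If $|I|\le t$, then $(c+I)+x$ is late and has at most $2t+2=\rho-4$ elements. By Steps 1 and 2, at most $8\eta h$ pairs are then sensitive for $I$.

Let $R\subseteq N_0$ have $t$ elements. If $\chi$ is constant on the subsets of $R$, then all points $c+I$ with $I\subseteq R$ lie in $D$. Adjacent points of $D$ lie in different codes, so $R$ is linear at $c$ in $A$.

If $\chi$ is not constant there, choose $I\subseteq R$ maximal with $\chi(I)\ne\chi(R)$. Then $R\setminus I$ is nonempty, and all its members are sensitive for $I$.

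Now choose $R$ as a uniformly random sequence of $t$ distinct pairs of $N_0$. Fix $j\ge1$ positions in the sequence, and condition on the set $I$ of pairs in the other positions. The probability that all $j$ pairs in the fixed positions are sensitive for $I$ is at most $(8\eta h/(|N_0|-t))^j\le(9\eta)^j$. So $R$ fails to be linear with probability at most
$$\sum_{j\ge1}\binom tj(9\eta)^j=(1+9\eta)^t-1\le10\eta t.$$
This proves (F2).

**Step 4.** *The codeword $x$ is simple in $C'$, and $y$ is simple in $C$.*

Write $\{c,c'\}=\{x,y\}$. Let $A$ be the code containing $c$, and let $A'$ be the other code. Then $c'$ is typical for $A$, and $c$ is typical for $A'$. By Step 3, $c$ has a frame in $A$. Suppose that $c$ is double in $A$.

By Lemma 4, one of the two fixed frames at $c$, say $N$, has at least $\eta h$ pairs outside $M_A(c')$. This frame belongs to the list $\mathcal L(c')$ for the code $A$. By (T2) for $c'$, some $V\in N$ has $\tau(V)<\eta$ and descends at $c'$, and hence at $x$.

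By (1), $c+V\prec x$, and $c+V+W\prec x$ for every late pair $W$. The two codes agree on all points preceding $x$. Since $c+V\notin A$, it follows that $c+V\notin A'$. It also follows that the perfect matching $N'=M_{A'}(c+V)$ has the same late pairs as $M_A(c+V)$. By (F1) and regularity,
$$|N'\cap N|\ge(1-12\eta)h.$$

Let $R$ be a uniformly random $t$-element subset of $N'$. The probability that $R\not\subseteq N$ is at most $12\eta t$. By (F2), the probability that $R\subseteq N$ and $R$ is not linear at $c$ in $A$ is at most $10\eta t$.

Suppose that $R$ is linear at $c$ in $A$, and that $I\subseteq R$ has even size and descends at $c$. Then $c+I\in A$, and $c+I\prec x$ by (1). So $c+I\in A'$.

Thus at most a fraction $22\eta t$ of the sets $R$ contain a subset $I$ of even size that descends at $c$ and has $c+I\notin A'$. Since $22\eta t<1/(4096t^2)$, this contradicts (T3) for the point $c$ and the code $A'$.

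**Step 5.** *$(y,U)$ is a fork of $C$, and $(x,U)$ is a fork of $C'$.*

By Steps 3 and 4, the matchings $N(y)$ (for $C$) and $N(x)$ (for $C'$) are defined. Both contain $N_0$, and hence $U$.

For $(y,U)$, we have $y+U=x$ and $M_C(x)=M$. Condition (K1) holds by the choice of $U$, and (K2) holds because $x=\min D$.

For $(x,U)$, we have $x+U=y$, and (K2) is exactly (3). To prove (K1), suppose that some $V\in M_{C'}(y)\cap N(x)$ is later than $U$. Then $V$ is late. Also $V\notin M$ by the choice of $U$, so $x+V\notin D$.

By (F1), $M_{C'}(x+V)$ contains at least $(1-8\eta)h$ pairs of $N(x)$. Since $|N(x)\setminus N_0|\le6\eta h$, it contains at least $(1-14\eta)h$ pairs $W\in N_0\subseteq M$. For each such $W$, the point $x+V+W\in C'$ is adjacent to $x+W\in C$, and so it lies in $D$. This contradicts Step 2 for $z=x+V$. Hence (K1) holds.

Both forks have location $\min\{x,y\}=x$. ∎

## 6. Proof of Theorem 1

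The lower bound is Vasil'ev's. For the upper bound, put $b=(1+20\eta)T$. Call a code $C$ *good for $\omega$* if $\omega$ is regular,
$$f(C)\le b,\qquad\text{and}\qquad|\operatorname{Exc}(C)|\le2^hm^{-3}.$$
By Lemma 5, Proposition 6 and Markov's inequality,
$$\Pr(f(C)>b)\le\frac1{(1-16\eta)(1+20\eta)}\le1-3\eta,\qquad\Pr\big(|\operatorname{Exc}(C)|>2^hm^{-3}\big)\le m^{-7}.$$
So every code is good with probability at least $3\eta-m^{-7}-2\exp(-\eta^4m/3)\ge\eta$. Fix a regular $\omega$ for which at least $\eta B(n)$ codes are good.

The number of possible exceptional sets of good codes is at most
$$(|X|+1)^{2^hm^{-3}}\le2^{T/m}.$$
Let $\mathcal F$ be the family of good codes with a given exceptional set. We claim that $|\mathcal F|\le2^b$.

Encode $C\in\mathcal F$ by scanning $X$ in the order $\prec$. At a point $x$, consider the members of $\mathcal F$ that agree with $C$ on all preceding points. If they all agree at $x$, write nothing. Otherwise write one bit, stating whether $x\in C$. Given $\mathcal F$, the resulting string determines $C$, and no such string is a prefix of another.

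A bit is written at $x$ only if $x=\min(C\triangle C')$ for some $C'\in\mathcal F$. By Proposition 9, $x$ is then the location of a fork of $C$. So each string has length at most $f(C)\le b$, which proves the claim.

It follows that $\eta B(n)\le2^{T/m}\,2^b$. Therefore
$$T\le\log_2B(n)\le\Big(1+20\eta+\frac1m\Big)T+\log_2\frac1\eta\le\big(1+21m^{-1/10}\big)T$$
for all sufficiently large $m$. ∎

## 7. Proof of Theorem 2

An $n$-ary quasigroup of order $k$ is a map $F:[k]^n\to[k]$ that takes every value exactly once on each axis-parallel line. Choose $F$ uniformly at random. Independently, choose for each of the $n$ coordinates its own uniformly random ordering of $[k]$. Use these orderings to order $[k]^n$ lexicographically.

For a cell $x$, let $L(x)$ be the number of symbols that $F$ does not take at any preceding cell on the $n$ lines through $x$. Given the orderings and the preceding values, $F(x)$ has at most $L(x)$ possible values. The chain rule for entropy gives
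$$\ln Q(n,k)\le\sum_{x\in[k]^n}\mathbb E\ln L(x).$$

Fix $F$, $x$ and a symbol $s\ne F(x)$. In each direction $i$, exactly one cell on the line through $x$ carries $s$. That cell follows $x$ with probability $1/2$, and this event depends only on the $i$-th ordering. So $s$ is counted in $L(x)$ with probability $2^{-n}$. The symbol $F(x)$ is always counted. Hence $\mathbb EL(x)=1+(k-1)2^{-n}$, and Jensen's inequality gives
$$\ln Q(n,k)\le k^n\ln\big(1+(k-1)2^{-n}\big)\le(k-1)(k/2)^n.\qquad∎$$
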